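\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Zar}{Zar}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{obs}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Multiplicity estimates for the higher Ramanujan equations}
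\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J81, 11G18, 14C17, 32M25}
\keywords{Moduli of abelian varieties; multiplicity estimates; foliations; quasimodular forms; Ax-Schanuel theorem}

\begin{document}

\begin{abstract}
The higher Ramanujan equations define a foliation on a moduli space $B_g$ of dimension $2g^2+g$, and Fonseca proved that all of its leaves are Zariski-dense. We make this theorem quantitative: a non-zero function of degree $D$ on $B_g$ vanishes along a leaf to order $O(D^4)$, uniformly in the point. At Hodge generic points we obtain the best possible exponent, $4-2/(g+1)$. For the graphs of the solutions, and in the Hilbert-Blumenthal case, we obtain the best possible exponents at every point.

The main tool is an extension of Nesterenko's multiplicity estimate at a regular point to foliations of arbitrary rank. We combine it with the Ax-Schanuel theorem and with a Wronskian argument.
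\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The Eisenstein series $E_2$, $E_4$, $E_6$ are algebraically independent functions. Transcendence proofs need a quantitative form of this fact: if $P$ is a non-zero polynomial of degree $D$, then $P(E_2,E_4,E_6)$ vanishes at a given point to order $O(D^3)$. Nesterenko \cite{Nes88}, \cite{Nes96} derived such \emph{multiplicity estimates} from differential equations, in this case those of Ramanujan.

Fonseca \cite{Fon} extended Ramanujan's equations to every dimension $g\ge1$. Let $B_g$ be the moduli space, taken here over $\CC$, of principally polarized abelian varieties $X$ of dimension $g$ with a \emph{symplectic-Hodge basis}. This is a symplectic basis $(\omega,\eta)=(\omega_1,\ldots,\omega_g,\eta_1,\ldots,\eta_g)$ of $H^1_{\rm dR}(X)$ in which the $\omega_i$ are holomorphic forms. The variety $B_g$ is smooth, irreducible and quasi-affine, of dimension $2g^2+g$. It carries $g(g+1)/2$ commuting and everywhere independent vector fields $v_{ij}$, $1\le i\le j\le g$, determined by
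\begin{equation}\label{eq-hre}
\nabla_{v_{ij}}\omega=\eta\,\mathbf{E}^{ij},\qquad \nabla_{v_{ij}}\eta=0 .
\end{equation}
Here $\nabla$ is the Gauss-Manin connection, and $\mathbf{E}^{ij}$ is the matrix with entries $1$ in positions $(i,j)$ and $(j,i)$ and $0$ elsewhere. These fields span the \emph{higher Ramanujan foliation}. One of its leaves is parametrized by a holomorphic map $\varphi_g:\HH_g\to B_g$ on the Siegel upper half-space, and $\varphi_1=(E_2,E_4,E_6)$.

\begin{theorem}[Fonseca \cite{Fon}]\label{intro-fonseca}
No leaf of the higher Ramanujan foliation is contained in a proper algebraic subset of $B_g$.
\end{theorem}

For a regular function $P$ on $B_g$ and a point $x$, let $\ord_xP$ be the order of vanishing at $x$ of the restriction of $P$ to the leaf through $x$. Theorem \ref{intro-fonseca} says that $\ord_xP$ is finite when $P\neq0$. Our purpose is to bound it in terms of the degree of $P$, measured in a fixed immersion of $B_g$ into an affine space.

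One may restrict $P$ to a general line of the leaf and apply the known estimates for a single vector field \cite{Nes88}, \cite{Bin16}. For $P$ of degree $D$, this gives $O(D^{2g^2+g})$, and we are not aware of a smaller exponent in the literature. On the other hand, a count of dimensions (Remark \ref{rem-optimal}) only produces, at every point, non-zero functions of degree at most $D$ with
\begin{equation}\label{eq-lower}
\ord_xP\ge cD^{4-\frac{2}{g+1}},\qquad c=c(g)>0 .
\end{equation}

\subsection{Multiplicity estimates; Siegel case}

We call a point of $B_g$ \emph{Hodge generic} if its abelian variety has Mumford-Tate group $\GSp_{2g}$.

\begin{theorem}[see Paragraph \ref{ss-siegel}]\label{intro-siegel}
There is a constant $C$, depending only on $g$ and on the chosen immersion, such that every non-zero function $P$ of degree at most $D$ on $B_g$ satisfies:
\begin{enumerate}
\item $\ord_xP\le CD^{4}$ for every $x\in B_g$;
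\item $\ord_xP\le CD^{4-\frac{2}{g+1}}$ for every Hodge generic $x\in B_g$.
\end{enumerate}
\end{theorem}

Thus no hypersurface section of degree $D$ contains the infinitesimal neighborhood of order $CD^4$ of a point in its leaf. By (\ref{eq-lower}), the exponent in (2) is the best possible, and $4$ is the smallest exponent that can serve for all $g$.

Fonseca also proved that the graph of $\varphi_g$ is Zariski-dense in $\Sym_g\times B_g$, where $\Sym_g$ is the space of symmetric matrices $t=(t_{kl})$. He interpreted this as a functional form of Grothendieck's Period Conjecture. The graph is an integral manifold of the fields
\begin{equation}\label{eq-graphfields}
\tilde v_{kl}=\frac{1}{2\pi i}\frac{\partial}{\partial t_{kl}}+v_{kl}.
\end{equation}
For the foliation that they span, we determine the exponent at all points.

\begin{theorem}[see Paragraph \ref{ss-graph}]\label{intro-graph}
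There is a constant $C$ such that every non-zero function $P$ of degree at most $D$ on $\Sym_g\times B_g$ vanishes along the leaves of (\ref{eq-graphfields}) to order at most $CD^{5-\frac{2}{g+1}}$, at every point. In particular,
\[
\ord_{\tau=\tau_0}P(\tau,\varphi_g(\tau))\le CD^{5-\frac{2}{g+1}}\qquad\text{for every }\tau_0\in\HH_g .
\]
The exponent is the best possible at every point.
\end{theorem}

\subsection{Foliations of higher rank}

Both theorems rest on the following general result.

\begin{theorem}[see Theorem \ref{thm-general}]\label{intro-general}
Let $M$ be an affine variety of dimension $N$, and let $L$ be the germ of the leaf, at a regular point $x$, of an algebraic foliation of rank $n$ on $M$. Assume that
\begin{equation}\label{eq-H}\tag{H}
\dim_x(Z\cap L)\le\frac nN\dim Z\quad\text{for every subvariety $Z\subset M$ containing $x$.}
\end{equation}
Then $\ord_xP\le CD^{N/n}$ for every non-zero function $P$ of degree at most $D$. The constant $C$ depends only on the embedding dimension and on the degrees of $M$ and of the vector fields defining the foliation.
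\end{theorem}

When $n=1$, condition (\ref{eq-H}) means that the leaf is Zariski-dense, and we recover the estimate of Nesterenko. For the higher Ramanujan foliation, we shall study (\ref{eq-H}) by means of the Ax-Schanuel theorem.

\subsection{The Hilbert-Blumenthal case and a conjecture}

Let $F$ be a totally real number field of degree $g$. Abelian varieties with real multiplication by its ring of integers give rise to a variety $B_F$ of dimension $3g$, a higher Ramanujan foliation of rank $g$, and a solution $\varphi_F:\HH^g\to B_F$; see \cite{Fon}. Here no point is exceptional, and the exponents are those of the elliptic case.

\begin{theorem}[see Paragraph \ref{ss-hilbert}]\label{intro-hilbert}
There is a constant $C$ such that:
\begin{enumerate}
\item $\ord_xP\le CD^3$ for every non-zero $P$ of degree at most $D$ on $B_F$ and every $x\in B_F$;
\item $\ord_{\tau=\tau_0}P(\tau,\varphi_F(\tau))\le CD^4$ for every non-zero $P$ of degree at most $D$ on $\Aff^g\times B_F$ and every $\tau_0\in\HH^g$.
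\end{enumerate}
Both exponents are the best possible at every point.
\end{theorem}

One exponent is left undetermined by these results.

\begin{conj}\label{conj}
The bound in Theorem \ref{intro-siegel} (2) holds at every point of $B_g$.
\end{conj}

For $g=1$, this is contained in Theorem \ref{intro-hilbert}. For $g\ge2$ we have not proved it: at points which are not Hodge generic, our exponent exceeds the conjectured one by $2/(g+1)$. Remark \ref{rem-obstacle} explains the obstacle.

\subsection{Scholia}

\subsubsection{}
The problem of extending Nesterenko's estimate to Hilbert modular forms was raised by Pellarin \cite{Pel}. The estimate he quotes is the one at the cusp, where the foliation is singular. Our results concern interior points only, and they do not involve the exponential coordinates at the cusp.

Exponents of the shape $N/n$ are familiar for invariant foliations on commutative algebraic groups, through Philippon's zero estimate \cite{Phi}. In that setting, differentiation does not increase degrees. For general foliations of higher rank, Gabrielov-Khovanskii \cite{GK} and Binyamini-Novikov \cite{BN} bounded intersection multiplicities of several functions on a leaf. For a single vector field, Binyamini and Salant \cite{BS} have recently obtained sharp archimedean zero estimates.

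\subsubsection{}
The proof of Theorem \ref{intro-general} follows the general plan of \cite{Nes88} and \cite{Nes96}. One measures the contact between a subvariety and the leaf, and one lowers the dimension of the subvariety while keeping track of this contact. The use of Samuel multiplicities for this purpose is due to Binyamini \cite{Bin14}, who proved a Rolle-type inequality in rank one and noted that his approach should extend to higher rank. Proposition \ref{prop-rolle} is modeled on that inequality.

In higher rank a subvariety may meet the leaf in positive dimension, so we truncate the leaf at order $T$ and study the effect of doubling $T$. A subvariety whose equations have large degree is not cut by their derivatives. It is cut by an auxiliary function constructed on a larger subvariety. The induction therefore involves both smaller and larger dimensions.

The Wronskian argument of Paragraph \ref{ss-graph} is in the tradition of Shidlovsky's lemma; see \cite{BB}.

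\section*{Terminology and conventions}

Varieties are complex and irreducible, and subvarieties are closed. The degree of a subvariety $Z\subset\Aff^s$ is that of its projective closure. A function on a locally closed subset of $\Aff^s$ has \emph{degree at most $D$}, where $D\ge1$, if it is the restriction of a polynomial of degree at most $D$. Pulling back by a fixed morphism from an affine variety multiplies degrees by a bounded factor.

We denote by $I(Z)_\ell$ the space of polynomials of degree at most $\ell$ vanishing on $Z$, and by $h_Z(\ell)$ the dimension of the space of functions of degree at most $\ell$ on $Z$. If $Q$ does not vanish identically on $Z$, then $Z\cdot Q$ is the cycle of zeros of $Q$ on $Z$. It has degree at most $\deg Z\deg Q$. The Zariski closure of an analytic germ $W$ is $\Zar(W)$.

A \emph{pointed foliated variety} of dimension $N$ and rank $n\ge1$ consists of a subvariety $M\subset\Aff^s$ of dimension $N$, a smooth point $x\in M$, and derivations $v_1,\ldots,v_n$ of $\cO(M)$ which are independent at $x$ and span an integrable distribution near $x$. The germ of the leaf at $x$ is denoted by $L$. We say that the \emph{complexity} is at most $\kappa$ if $s$, $\deg M$, and the degrees of the images of the coordinates under the $v_i$ are at most $\kappa$.

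We write $e(\fa;R)$ for the Samuel multiplicity, and $\overline{\fa}$ for the integral closure of an ideal. If $\mathfrak b\subset\overline\fa$, then $e(\fa;R)\le e(\mathfrak b;R)$.

\part{Multiplicity estimates for foliations}

\section{Contact between a subvariety and a leaf}

In this section we fix a pointed foliated variety, and we prove two local results on the contact between its subvarieties and $L$.

\subsection{Contact multiplicities}\label{ss-contact}

Choose holomorphic coordinates $(z_1,\ldots,z_n,y_1,\ldots,y_{N-n})$ centered at $x$ in which the leaves are the fibers of $y$. For an integer $T\ge1$, set
\[
\fa_T=(z_1^T,\ldots,z_n^T,y_1,\ldots,y_{N-n}).
\]
This ideal contains a power of the maximal ideal of $x$, so it comes from an algebraic ideal. Every function $P$ with $\ord_xP\ge T$ lies in $\overline{\fa_T}$.

\begin{defi}
For a subvariety $Z\subset M$ containing $x$, set $e_T(Z)=e(\fa_T;\cO_{Z,x})$. If $x\notin Z$, set $e_T(Z)=0$. We extend $e_T$ to cycles by linearity.
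\end{defi}

We have $e_T(\{x\})=1$ and $e_T(M)=T^n$. If $\dim Z=d$, then
\begin{equation}\label{eq-trivial}
e_1(Z)\le\deg Z,\qquad e_{2T}(Z)\le2^de_T(Z),
\end{equation}
the second inequality because $\fa_T^2\subset\overline{\fa_{2T}}$.

Suppose that $x\in Z$ and $d\ge1$. Let $\widetilde Z$ be the normalized blow-up of $Z$ along $\fa_T$. Denote by $E_\nu$ the components of its exceptional divisor, and by $\nu$ the order of vanishing along $E_\nu$. The $N$ generators of $\fa_T$ define a finite morphism $E_\nu\to\PP^{N-1}$. Let $d_\nu$ be the degree of $E_\nu$ with respect to the pullback of $\cO(1)$. We shall use the classical formulas (\cite{Rees}; cf. \cite{Ful} 4.3)
\begin{equation}\label{eq-rees}
e_T(Z)=\sum_\nu d_\nu\,\nu(\fa_T),\qquad e_T(Z\cdot Q)=\sum_\nu d_\nu\,\nu(Q),
\end{equation}
where $Q$ is any non-zero regular function on $Z$. In particular,
\begin{equation}\label{eq-cut}
e_T(Z)\le e_T(Z\cdot Q)\quad\text{if $Q$ is integral over $\fa_T\cO_{Z,x}$.}
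\end{equation}

\subsection{Auxiliary functions}

The next lemma is a case of a known inequality between colength and multiplicity \cite{MQS}. We include a short analytic proof.

\begin{lemma}\label{lem-dirichlet}
Let $Z\ni x$ be a subvariety of dimension $d\ge1$. If $h_Z(\ell)>e_T(Z)$, then some non-zero function of degree at most $\ell$ on $Z$ is integral over $\fa_T\cO_{Z,x}$.
\end{lemma}

\begin{proof}
Let $V$ be the space of functions of degree at most $\ell$ on $Z$, endowed with any norm. Let $f_1,\ldots,f_d$ generate a reduction of $\fa_T\cO_{Z,x}$. The map $f=(f_1,\ldots,f_d)$ presents a neighborhood of $x$ in $Z$ as a branched covering of degree $e=e_T(Z)$ of a ball in $\CC^d$. Each $Q\in V$ is a root of its characteristic polynomial $X^e+\sum_{i=1}^e\chi_i(Q)X^{e-i}$. The $\chi_i(Q)$ are holomorphic on the ball, and they depend polynomially on $Q$.

Let $b$ be a point of the ball outside the branch locus. Since $\dim V>e$, some $Q_b\in V$ of norm $1$ vanishes at the $e$ points of $f^{-1}(b)$. Then $\chi_i(Q_b)$ vanishes to order at least $i$ at $b$. Let $b$ tend to $0$ along a sequence for which $Q_b$ converges. The limit $Q$ is non-zero, and $\chi_i(Q)$ vanishes to order at least $i$ at $0$. Hence $Q$ is integral over $(f_1,\ldots,f_d)$.
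\end{proof}

\subsection{A Rolle-type inequality}

\begin{prop}\label{prop-rolle}
Let $Z\ni x$ be a subvariety of dimension $d\ge1$, let $0\le k<n$, and put $r=n-k$. Let $Q_1,\ldots,Q_r$ be polynomials vanishing on $Z$, and let $J$ be an $r\times r$ minor of the matrix $(v_iQ_b)$ which does not vanish identically on $Z$. Then, for every $T\ge2$,
\[
e_{2T}(Z)\le2^ke_T(Z)+2^{d+1}e_T(Z\cdot J).
\]
\end{prop}

We keep the notation of Paragraph \ref{ss-contact} and put $u_i=z_i^T$. Let $C_\nu\subset\CC^N$ be the affine cone over the image of $E_\nu$ in $\PP^{N-1}$. It is a variety of dimension $d$ in the space with coordinates $(u,y)$. Let $j_\nu\le d$ be the dimension of its projection to the space of the $u_i$. The proposition will follow from two lemmas.

\begin{lemma}\label{lem-double}
We have $e_{2T}(Z)\le\sum_\nu2^{j_\nu}d_\nu\,\nu(\fa_T)$.
\end{lemma}

\begin{proof}
The analytic local ring $R$ of $Z$ at $x$ is a finite $\CC\{u,y\}$-module. Let $\gr R$ be its graded module for the ideal $(u,y)$, and set $\fq=(u_1^2,\ldots,u_n^2,y)$. Since $\fq$ is generated by monomials, $\gr(R/\fq^mR)$ is a quotient of $\gr R/\fq^m\gr R$ for every $m$. Comparing lengths, we get
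\[
e_{2T}(Z)=e(\fq;R)\le e(\fq;\gr R).
\]
Now $\operatorname{Proj}\gr R$ is the exceptional divisor of the blow-up of $Z$ along $\fa_T$, and its cycle is the direct image of $\sum_\nu\nu(\fa_T)E_\nu$. By additivity of multiplicities,
\[
e(\fq;\gr R)=\sum_\nu\nu(\fa_T)\frac{d_\nu}{\deg C_\nu}\,e(\fq;\cO_{C_\nu,0}).
\]

It remains to show that $e(\fq;\cO_{C_\nu,0})\le2^{j}\deg C_\nu$, where $j=j_\nu$. By Noether normalization, there are linear forms $l_1,\ldots,l_j$ in $u$ over which the $u_i$ are integral on $C_\nu$. The functions $l_1^2,\ldots,l_j^2,y_1,\ldots,y_{N-n}$ lie in $\overline\fq$, and their only common zero on $C_\nu$ is $0$. Thus $d$ general linear combinations of them form a system of parameters of $\cO_{C_\nu,0}$. After Gaussian elimination, $d-j$ of these combinations are linear forms in $y$, and the others have degree at most $2$. By B\'ezout's theorem (\cite{Ful} 12.3), their intersection multiplicity with $C_\nu$ at $0$ is at most $2^j\deg C_\nu$.
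\end{proof}

\begin{lemma}\label{lem-jac}
If $j_\nu>k$, then $\nu(J)\ge(1-1/T)\,\nu(\fa_T)$.
\end{lemma}

\begin{proof}
Put $a=\nu(\fa_T)$. After renumbering the $z_i$, we may choose among the coordinates $(u,y)$ functions $\xi_1,\ldots,\xi_d$ which are algebraically independent on $C_\nu$, with $\xi_i=u_i$ for $i\le k+1$.

Near a general point of $E_\nu$, take holomorphic coordinates $(t,w)$ on $\widetilde Z$ with $E_\nu=\{t=0\}$, and write $\xi_i=t^a\xi_i^*(t,w)$. By algebraic independence, the map $(t,w)\mapsto(t^a\xi_i^*(0,w))_{1\le i\le d}$ has generic rank $d$. Therefore the forms $d\xi_i/\xi_i$ are a basis of $\Omega^1_{\widetilde Z}(\log E_\nu)$ at a general point of $E_\nu$. The dual basis $\vartheta_1,\ldots,\vartheta_d$ consists of holomorphic vector fields tangent to $E_\nu$, so $\nu(\vartheta_if)\ge\nu(f)$ for every $f$.

For $i\le k+1$, set $\partial_i=Tz_i^{-1}\vartheta_i$. We have $\nu(z_i)=a/T$ for these $i$, while $\nu(z_{i'})\ge a/T$ and $\nu(y_l)\ge a$ for all $i'$ and $l$. Hence
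\[
\partial_iz_{i'}=\delta_{ii'}\ \ (i'\le k+1),\qquad\nu(\partial_iz_{i'})\ge0\ \ (i'>k+1),\qquad\nu(\partial_iy_l)\ge a-a/T .
\]
Let $\mathfrak c$ be the ideal of elements of order at least $a-a/T$ in the valuation ring of $\nu$. Applying $\partial_i$ to the identity $Q_b=0$ on $\widetilde Z$, we obtain
\[
\frac{\partial Q_b}{\partial z_i}\equiv-\sum_{i'>k+1}(\partial_iz_{i'})\frac{\partial Q_b}{\partial z_{i'}}\pmod{\mathfrak c}\qquad(i\le k+1,\ b\le r).
\]
Modulo $\mathfrak c$, the rows of the $n\times r$ matrix $(\partial Q_b/\partial z_i)$ are thus combinations of $r-1$ of them. So all of its $r\times r$ minors lie in $\mathfrak c$. The $v_i$ are holomorphic combinations of the $\partial/\partial z_i$, and hence $J\in\mathfrak c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-rolle}]
In Lemma \ref{lem-double}, the terms with $j_\nu\le k$ contribute at most $2^ke_T(Z)$, by (\ref{eq-rees}). For the other terms, Lemma \ref{lem-jac} gives $\nu(\fa_T)\le2\nu(J)$. They contribute at most $2^{d+1}\sum_\nu d_\nu\nu(J)=2^{d+1}e_T(Z\cdot J)$.
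\end{proof}

\section{The general multiplicity estimate}

We now combine the local results of the last section with bounds for degrees.

\subsection{Statement of the theorem}

\begin{theorem}\label{thm-general}
For every $\kappa$ there is a constant $C$ with the following property. Consider a pointed foliated variety of dimension $N$, rank $n$, and complexity at most $\kappa$, which satisfies (\ref{eq-H}). Put $\theta=n/N$. Then:
\begin{enumerate}
\item $e_T(Z)\le C\deg Z\cdot T^{\theta\dim Z}$ for every subvariety $Z\subset M$ and every power $T$ of $2$;
\item $\ord_xP\le CD^{N/n}$ for every non-zero function $P$ of degree at most $D$ on $M$.
\end{enumerate}
\end{theorem}

\begin{obs}\label{rem-optimal}
The exponent in (2) can never be lowered. Indeed, $h_M(D)\ge\binom{D+N}{N}$, and the inequality $\ord_xP\ge T$ amounts to at most $T^n$ linear conditions on $P$. So some non-zero $P$ of degree at most $D$ has $\ord_xP\ge cD^{N/n}$, with $c=c(N)>0$. This argument does not use (\ref{eq-H}). It proves (\ref{eq-lower}) and all the assertions of optimality in the introduction.
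\end{obs}

\subsection{Auxiliary lemmas}

For a subvariety $Z\subset\Aff^s$, let $\delta(Z)$ be the least integer $\delta\ge1$ such that $Z$ is an irreducible component of the zero set of $I(Z)_\delta$.

\begin{lemma}\label{lem-cp}
If $d=\dim Z\ge1$ and $\delta\ge\delta(Z)$, then $h_Z(3s\delta)>\delta^d\deg Z$.
\end{lemma}

\begin{proof}
Put $m=(s-d)(\delta(Z)-1)$. Chardin and Philippon (\cite{CP} Corollaire 3; see also \cite{BaSo} Theorem 2.5) proved that $h_Z(\ell)\ge\binom{\ell-m+d}{d}\deg Z$ for $\ell>m$. For $\ell=3s\delta$ we have $\ell-m\ge2d\delta$, and the binomial coefficient exceeds $\delta^d$.
\end{proof}

The next lemma is a standard consequence of Nadel's vanishing theorem.

\begin{lemma}\label{lem-reduced}
If $Z\ne\Aff^s$ and $\delta=\delta(Z)$, then $I(Z)_{s\delta}$ generates the ideal of $Z$ at the generic point of $Z$.
\end{lemma}

\begin{proof}
Let $\mathfrak b$ be the ideal sheaf on $\PP^s$ generated by the homogenizations of degree $\delta$ of the elements of $I(Z)_\delta$. Let $\gamma$ be its log canonical threshold at the generic point of $Z$, so that $\gamma\le\operatorname{codim}Z\le s$. At this point the multiplier ideal $\mathcal J=\mathcal J(\mathfrak b^\gamma)$ is non-trivial and radical, so it equals the ideal of $Z$.

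By Nadel's theorem (\cite{Laz} 9.4), $H^i(\PP^s,\mathcal J(\ell))=0$ when $i>0$ and $\ell+s+1>\gamma\delta$. Hence $\mathcal J$ is $s\delta$-regular in the sense of Castelnuovo and Mumford, and $\mathcal J(s\delta)$ is globally generated.
\end{proof}

In the rest of this section we work under the hypotheses of Theorem \ref{thm-general}. The letter $c$ denotes constants at least $1$ which depend only on $\kappa$ and may change from line to line. Condition (\ref{eq-H}) enters only through the next lemma.

\begin{lemma}\label{lem-minor}
Let $Z\ni x$ be a subvariety of $M$ of dimension $d$, with $1\le d<N$. There is a polynomial $J$ of degree at most $c\,\delta(Z)$, not identically zero on $Z$, such that
\[
e_{2T}(Z)\le2^{\theta d}e_T(Z)+2^{d+1}e_T(Z\cdot J)\qquad\text{for every }T\ge2 .
\]
\end{lemma}

\begin{proof}
Let $k$ be the dimension of the intersection of the tangent space of $Z$ with the span of the $v_i$, at a general point of $Z$. On a local branch of $Z$ at $x$, the map $y$ has generic rank $d-k$. By semicontinuity of the dimension of fibers, $\dim_x(Z\cap L)\ge k$. So (\ref{eq-H}) gives $k\le\theta d<n$.

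By Lemma \ref{lem-reduced}, the matrix $(v_iQ)$, where $Q$ runs over $I(Z)_{s\delta(Z)}$, has generic rank $n-k$ on $Z$. Let $J$ be a minor of order $n-k$ which is non-zero on $Z$. Its degree is at most $n(s\delta(Z)+\kappa)$, and Proposition \ref{prop-rolle} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm-general}}

Fix a power $T_0$ of $2$. For $0\le d\le N$, let $A_d$ be the least real number $\ge1$ such that
\[
e_T(Z)\le A_d\deg Z\cdot T^{\theta d}
\]
for all subvarieties $Z\subset M$ of dimension $d$ and all powers $T\le T_0$ of $2$. The same inequality then holds for effective cycles. The $A_d$ are finite by (\ref{eq-trivial}), and $A_0=A_N=1$. We must bound them independently of $T_0$.

\begin{lemma}\label{lem-recursion}
Let $1\le d<N$ and $\alpha=\max_{d'>d}A_{d'}^{1/d'}$. Then $A_d\le c\,\alpha A_{d-1}$.
\end{lemma}

\begin{proof}
Let $Z\ni x$ have dimension $d$. Set
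\[
\delta=\delta(Z),\qquad\epsilon(T)=\frac{e_T(Z)}{\deg Z\cdot T^{\theta d}},\qquad\mu(T)=\lceil\kappa\alpha T^\theta\rceil .
\]
Let $T_1\ge2$ be the least power of $2$ such that $\delta\le(3s)^N\mu(T_1)$. We prove that $\epsilon(T)\le c\,\alpha A_{d-1}$ for every power $T\le T_0$ of $2$. For $T=1$, this follows from (\ref{eq-trivial}).

\emph{The range $2\le T<T_1$.} For $0\le i\le N$, put $\mu_i=(3s)^i\mu(T)$, and let $Y_i$ be the zero set of $I(Z)_{\mu_i}$. Since $M$ is the zero set of polynomials of degree at most $\deg M\le\mu_0$, we have $M\supset Y_0\supset\cdots\supset Y_N$. Let $d_i$ be the largest dimension of a component of $Y_i$ containing $Z$. As $\delta>\mu_N$, we have
\[
N\ge d_0\ge\cdots\ge d_N>d .
\]
So $d_i=d_{i+1}$ for some $i<N$. Call this value $d'$, and let $Z'\supset Z$ be a component of $Y_{i+1}$ of dimension $d'$. It is also a component of $Y_i$, whence $\delta(Z')\le\mu_i$. By Lemma \ref{lem-cp},
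\[
h_{Z'}(\mu_{i+1})>\mu(T)^{d'}\deg Z'\ge A_{d'}T^{\theta d'}\deg Z'\ge e_T(Z').
\]
Lemma \ref{lem-dirichlet} gives a polynomial $Q$ of degree at most $\mu_{i+1}$ which is non-zero on $Z'$ and integral over $\fa_T\cO_{Z',x}$. It is then integral over $\fa_T\cO_{Z,x}$. It is also non-zero on $Z$, because every element of $I(Z)_{\mu_{i+1}}$ vanishes on $Z'$. By (\ref{eq-cut}),
\[
e_T(Z)\le e_T(Z\cdot Q)\le A_{d-1}\,\mu_N\deg Z\cdot T^{\theta(d-1)} .
\]
Since $\mu_N\le c\,\alpha T^\theta$, we get $\epsilon(T)\le c\,\alpha A_{d-1}$.

\emph{The range $T_1\le T\le T_0$.} By (\ref{eq-trivial}) and the cases already treated,
\[
\epsilon(T_1)\le2^d\epsilon(T_1/2)\le c\,\alpha A_{d-1}.
\]
The polynomial $J$ of Lemma \ref{lem-minor} satisfies $e_T(Z\cdot J)\le cA_{d-1}\delta\deg Z\cdot T^{\theta(d-1)}$. That lemma therefore yields
\[
\epsilon(2T)\le\epsilon(T)+cA_{d-1}\delta\,T^{-\theta}.
\]
We sum over $T_1,2T_1,4T_1,\ldots$, and use that $\theta\ge1/\kappa$. This gives $\epsilon(T)\le\epsilon(T_1)+cA_{d-1}\delta\,T_1^{-\theta}$ throughout the range. Finally, $\delta\,T_1^{-\theta}\le c\,\alpha$ by the choice of $T_1$.
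\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
For $d\ge1$, put $a_d=A_d^{1/d}$ and $b_d=\max_{d'\ge d}a_{d'}$. We show by induction on $d$ that $a_d\le c\,b_{d+1}$ for $1\le d<N$. For $d=1$, this is Lemma \ref{lem-recursion}. Let $d>1$. We may assume that $a_d\ge b_{d+1}$, so that $b_d=a_d$. Then $a_{d-1}\le c\,a_d$ by induction, and Lemma \ref{lem-recursion} gives
\[
a_d^d\le c\,b_{d+1}a_{d-1}^{d-1}\le c\,b_{d+1}a_d^{d-1},
\]
as required. It follows that $b_d\le c\,b_{d+1}$ for $1\le d<N$. As $b_N=1$, all the $A_d$ are bounded in terms of $\kappa$ alone. Since $T_0$ is arbitrary, this proves (1).

Let $P$ be as in (2), and let $T$ be a power of $2$ with $T\le\ord_xP$. Then $P\in\overline{\fa_T}$. By (\ref{eq-cut}) and (1),
\[
T^n=e_T(M)\le e_T(M\cdot P)\le cD\,T^{\theta(N-1)}=cD\,T^{n-n/N}.
\]
Hence $T\le(cD)^{N/n}$, which proves (2).
\end{proof}

\part{The higher Ramanujan foliation}

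\section{Zariski closures of germs contained in a leaf}

This section provides the inequalities needed to check (\ref{eq-H}). We treat the two moduli problems together, with the following notation.
\[
\begin{array}{l|ccccc}
 & B & G & \cD & n & N\\ \hline
\text{Siegel} & B_g & \Sp_{2g} & \HH_g & g(g+1)/2 & 4n-g\\
\text{Hilbert-Blumenthal} & B_F & \SL_2^g & \HH^g & g & 3g
\end{array}
\]
Thus $N=\dim B=\dim G$ and $n=\dim\cD$. We identify $\Aff^n$ with the space of symmetric (resp. diagonal) matrices $t$ of order $g$.

In the Hilbert-Blumenthal case, the embeddings of $F$ split $H^1_{\rm dR}$ into $g$ symplectic planes, and we only consider bases adapted to this splitting. The higher Ramanujan foliation is spanned by the $g$ fields $v_{jj}$ characterized by (\ref{eq-hre}), and the graph of $\varphi_F$ is an integral manifold of the corresponding fields (\ref{eq-graphfields}).

\subsection{The bundle of symplectic frames}\label{ss-frames}

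Take a fine moduli space with level structure for our moduli problem. Cover it by finitely many irreducible affine open subsets, each admitting \'etale coordinates and a symplectic-Hodge basis. Fix one of them, $U$, and such a basis $b^0$ over $U$.

The variety of all symplectic bases of $H^1_{\rm dR}$ over $U$ is
\[
\widetilde M=U\times G,
\]
where $(\xi,h)$ stands for the basis $b^0(\xi)h$. The Gauss-Manin connection makes $\widetilde M$ a flat principal $G$-bundle over $U$. We foliate it by its horizontal leaves.

The symplectic-Hodge bases form the affine variety $M=U\times G_0$, where $G_0\subset G$ is the group of block upper triangular matrices. The natural map $M\to B$ is \'etale, and we endow $M$ with the pullback of the higher Ramanujan foliation. As $U$ varies, these finitely many maps cover $B$. It therefore suffices to prove our estimates with $M$ in place of $B$.

\begin{lemma}\label{lem-frames}
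The map
\[
\Aff^n\times M\to\widetilde M,\qquad(t,(\omega,\eta))\mapsto(\zeta,\eta),\quad\text{where }\zeta=\omega-2\pi i\,\eta t,
\]
is an isomorphism onto the open subset where the lower right block $h_{22}$ of $h$ is invertible. It takes the foliation (\ref{eq-graphfields}) to the horizontal foliation. On a leaf, $t$ is the period map, written in an algebraic chart of the compact dual of $\cD$.
\end{lemma}

\begin{proof}
An element $h\in G$ has $h_{22}$ invertible if and only if it is the product of an element of $G_0$ and a block lower unipotent matrix, and this factorization is unique. This proves the first assertion. By (\ref{eq-hre}), both $\zeta$ and $\eta$ are horizontal along the fields $\tilde v_{kl}$. This proves the second, since both foliations have rank $n$. Finally, in the horizontal basis $(\zeta,\eta)$, the Hodge subspace is spanned by the components of $\omega=\zeta+2\pi i\,\eta t$.
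\end{proof}

\subsection{Application of the Ax-Schanuel theorem}

We use the following form of the Ax-Schanuel theorem. The case of Shimura varieties goes back to Mok, Pila and Tsimerman \cite{MPT}.

\begin{theorem}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo; \cite{BCFN} Theorem A]\label{thm-as}
Let $H$ be a connected semisimple group. Consider an algebraic flat principal $H$-bundle over a smooth variety $S$, with Zariski-dense horizontal leaves. Let $W$ be an irreducible analytic germ in a leaf, whose projection is Zariski-dense in $S$. Then $\dim\Zar(W)\ge\dim W+\dim H$.
\end{theorem}

We also need the following facts, due to Deligne, Andr\'e \cite{And} and Moonen \cite{Moo}. Let $H$ be the identity component of the algebraic monodromy group of a polarized abelian scheme over a smooth variety. Then $H$ is a semisimple $\QQ$-group, and it is normal in the generic Mumford-Tate group. The period map takes its values in a single orbit $\cD_H$ of $H(\RR)^+$. This orbit is a closed complex submanifold of the period domain, it is the Hermitian symmetric space of $H(\RR)^+$, and it is open in the corresponding orbit of $H(\CC)$ in the compact dual.

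\begin{prop}\label{prop-dim}
Let $m\ge1$ and $\xi\in U^m$. There is a countable set $\mathcal S_\xi$ of germs of submanifolds of $U^m$ at $\xi$ with the following property. Let $W$ be an irreducible analytic germ of dimension $k\ge1$, at a point above $\xi$, contained in a leaf of $\widetilde M^m$ or of $M^m$. Then $W$ projects into a member of $\mathcal S_\xi$, of dimension $\sigma\ge k$, such that
\begin{align}
\dim\Zar(W)&\ge k+4\sigma-\min(\sigma,mg)&&\text{if }W\subset\widetilde M^m,\label{eq-dim1}\\
\dim\Zar(W)&\ge k+3\sigma-\min(\sigma,mg)&&\text{if }W\subset M^m.\label{eq-dim2}
\end{align}
In the Siegel case, if $m=1$ and $\xi$ is Hodge generic, then $\sigma=n$.
\end{prop}

\begin{proof}
Trivialize rational cohomology near $\xi$. The period map $\tau$ identifies a neighborhood of $\xi$ with an open subset of $\cD^m$. Let $\mathcal S_\xi$ consist of the germs of those orbits $H(\RR)^+\tau(\xi)$ which are complex submanifolds of $\cD^m$, where $H$ runs over the $\QQ$-subgroups of $\Sp_{2g}^m$. This set is countable.

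Suppose first that $W\subset\widetilde M^m$. The leaf is locally isomorphic to $U^m$, so the projection $W_0$ of $W$ is irreducible of dimension $k$. Let $S$ be the smooth locus of $\Zar(W_0)$. Let $H$ be its connected algebraic monodromy group, with base point in $W_0\cap S$. Since $W_0$ is irreducible and $\cD_H$ is closed, we have $\tau(W_0)\subset\cD_H$. So $\cD_H=H(\RR)^+\tau(\xi)$ defines a member of $\mathcal S_\xi$, of dimension $\sigma\ge k$.

Pass to a finite \'etale cover of $S$ with connected algebraic monodromy, and replace $W$ by its germ at a general point. This does not change $\dim\Zar(W)$. The Gauss-Manin connection has regular singularities, so the Zariski closure of a horizontal leaf over this cover is a flat principal bundle under a conjugate of $H_\CC$. Theorem \ref{thm-as} gives
\begin{equation}\label{eq-as}
\dim\Zar(W)\ge k+\dim H .
\end{equation}

Let $\operatorname{Lie}H(\RR)=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition, so that $\dim_\RR\mathfrak p=2\sigma$. Let $\mathfrak s\subset\mathfrak p$ be a maximal abelian subspace. Its dimension $\rho$ is the real rank of $H$. The conjugates of $\mathfrak s$ under the maximal compact subgroup cover $\mathfrak p$ (\cite{Hel} V.6). Hence $\dim\mathfrak k+\rho\ge2\sigma$, that is,
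\[
\dim H\ge4\sigma-\rho .
\]
We have $\rho\le\sigma$, because $\mathfrak s$ is isotropic for the K\"ahler form. We also have $\rho\le mg$, the real rank of $\Sp_{2g}^m$. Together with (\ref{eq-as}), this proves (\ref{eq-dim1}).

Suppose now that $W\subset M^m$. By Lemma \ref{lem-frames}, it lifts isomorphically to a germ $\widetilde W$ in a horizontal leaf of $(\Aff^n\times M)^m\subset\widetilde M^m$. By the same lemma, $t(\widetilde W)$ lies in an algebraic set of dimension $\sigma$, namely the orbit $H(\CC)\tau(\xi)$ written in a chart. Therefore $\dim\Zar(\widetilde W)\le\dim\Zar(W)+\sigma$, and (\ref{eq-dim2}) follows from (\ref{eq-dim1}).

Finally, if $m=1$ and $\xi$ is Hodge generic, then the generic Mumford-Tate group of $S$ is $\GSp_{2g}$, since Mumford-Tate groups can only decrease under specialization. Its normal semisimple subgroup $H$ is non-trivial because $\sigma\ge1$. So $H=\Sp_{2g}$ and $\sigma=n$.
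\end{proof}

\section{Proofs of the multiplicity estimates on $B_g$ and $B_F$}

We keep the notation of the last section. To check (\ref{eq-H}) for a pointed foliated variety, it suffices to show that $\dim\Zar(W)/\dim W$ is at least the ratio of the dimension to the rank, for every irreducible germ $W\subset L$ of positive dimension at the base point.

\subsection{Proof of Theorem \ref{intro-siegel}}\label{ss-siegel}

We begin with part (2).

\begin{proof}[Proof of Theorem \ref{intro-siegel} (2)]
Let $x\in M$ be Hodge generic, and let $W\subset L$ have dimension $k$, with $1\le k\le n$. By (\ref{eq-dim2}) with $\sigma=n$,
\[
\dim\Zar(W)\ge k+3n-g=k+N-n\ge\frac Nn\,k .
\]
So (\ref{eq-H}) holds and Theorem \ref{thm-general} applies. The complexity does not depend on $x$, so neither does the constant.
\end{proof}

At other points, (\ref{eq-H}) may fail on $M$. We shall see that it holds on a very general section of $M^3$ of codimension $g$.

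\begin{proof}[Proof of Theorem \ref{intro-siegel} (1)]
Let $x\in M$, and let $P$ be a non-zero function of degree at most $D$ on $M$. Put $x'=(x,x,x)\in M^3$, and let $\xi\in U^3$ be its image. Let $P'$ be the pullback of $P$ by the first projection $M^3\to M$.

Choose very general affine-linear forms $l_1,\ldots,l_g$ in the coordinates of $U^3$, vanishing at $\xi$. Since $\mathcal S_\xi$ is countable and $g<3n$, we may assume the following.
\begin{enumerate}
\item[(i)] The $dl_b$ are independent on the tangent space of $U^3$ at $\xi$. On the tangent space of each member of $\mathcal S_\xi$ of dimension $\sigma$, they have rank $\min(\sigma,g)$.
\item[(ii)] Let $U'$ be the component of $\{l_1=\cdots=l_g=0\}$ through $\xi$. Then $P'$ is not identically zero on $M'=U'\times G_0^3$.
\end{enumerate}
For (ii), note that $P'$ vanishes on entire fibers of $M^3\to U^3$ only above a proper closed subset.

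The variety $M'$ is smooth at $x'$. Near this point it is foliated by its intersections with the leaves of $M^3$. The rank and the dimension are
\[
n'=3n-g,\qquad N'=3N-g=4n' .
\]
To bound the complexity, number the higher Ramanujan fields $w_1,\ldots,w_{3n}$ of $M^3$ so that $\det(w_al_b)_{a,b\le g}$ does not vanish at $x'$. For $g<j\le3n$, expand the determinant with rows $(w_al_1,\ldots,w_al_g,w_a)$, $a\in\{1,\ldots,g,j\}$, along its last column. This gives $n'$ derivations which kill the $l_b$ and span the foliation of $M'$ near $x'$. Their degrees, and $\deg M'$, are bounded independently of $x$ and of the $l_b$.

Let $W$ be an irreducible germ of dimension $k\ge1$ in the leaf of $M'$ at $x'$. It projects into $U'$ and into a member of $\mathcal S_\xi$ of dimension $\sigma$, so (i) gives $k\le\sigma-g$. By (\ref{eq-dim2}) with $m=3$,
\[
\dim\Zar(W)\ge k+3(\sigma-g)\ge4k .
\]
Thus $M'$ satisfies (\ref{eq-H}) at $x'$. The order of vanishing can only increase on restriction to a submanifold of a leaf. By Theorem \ref{thm-general},
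\[
\ord_xP\le\ord_{x'}(P'|_{M'})\le CD^4,
\]
with $C$ independent of $x$ and $P$.
\end{proof}

\subsection{Proof of Theorem \ref{intro-graph}}\label{ss-graph}

We use Theorem \ref{thm-general} at a single Hodge generic point. A Wronskian then transfers the estimate to all points.

Let $V_D$ be the space of functions on $\widetilde M=U\times G$ of degree at most $D$ in the coordinates of $U$ and at most $D$ in the entries of $h$. Its dimension lies between two positive multiples of $D^{n+N}$. So $\dim V_{2D}\le c\dim V_D$, where $c$ now denotes constants depending only on $U$ and on our fixed choices.

By Lemma \ref{lem-frames}, a function of degree at most $D$ on $\Sym_g\times B_g$ becomes an element of $V_{cD}$ after multiplication by a power of $\det h_{22}$. This does not change its order at any point of $\Aff^n\times M$. Since $1+N/n=5-2/(g+1)$, Theorem \ref{intro-graph} follows from the next proposition.

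\begin{prop}
In the Siegel case, every non-zero $P\in V_D$ satisfies $\ord_pP\le cD^{1+N/n}$ at every point $p\in\widetilde M$.
\end{prop}

\begin{proof}
Let $\partial_1,\ldots,\partial_n$ be the horizontal lifts to $\widetilde M$ of the vector fields dual to \'etale coordinates on $U$. They commute with each other and with right translations by $G$. We have $\partial_ih=-\Omega_ih$, where the $\Omega_i$ are the matrices of the connection in the basis $b^0$, with entries in $\cO(U)$. So each $\partial_i$ raises the degree in the coordinates of $U$ by at most a constant.

Fix $p_0\in\widetilde M$ above a Hodge generic point. By (\ref{eq-dim1}), a germ $W$ of dimension $k\ge1$ in the leaf at $p_0$ satisfies
\[
\dim\Zar(W)\ge k+N\ge\frac{n+N}{n}\,k .
\]
By Theorem \ref{thm-general}, every non-zero element of $V_{2D}$ has order at most $T_1=cD^{1+N/n}$ at $p_0$.

Put $r=\dim V_{2D}$. There are thus multi-indices $\alpha_1,\ldots,\alpha_r$, with $|\alpha_i|\le T_1$, such that the linear forms $f\mapsto(\partial^{\alpha_i}f)(p_0)$ are a basis of the dual of $V_{2D}$. For a basis $f_1,\ldots,f_r$ of $V_{2D}$, consider
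\[
\Delta=\det(\partial^{\alpha_i}f_j)_{1\le i,j\le r}.
\]
This function is non-zero at $p_0$, and a change of basis multiplies it by a non-zero constant.

The group $G$ acts on $V_{2D}$ by right translations. It acts with determinant $1$, since it has no non-trivial character. Hence $\Delta$ is $G$-invariant: it is a non-zero function on $U$, of degree at most $r(2D+cT_1)$. By B\'ezout's theorem, its multiplicity at any point of $U$ is at most $crT_1$. The leaves are locally isomorphic to $U$, so
\[
\ord_p\Delta\le crT_1\qquad\text{for every }p\in\widetilde M .
\]

Now suppose that $\ord_pP\ge T>T_1$. Choose the basis $(f_j)$ so that its first $r'=\dim V_D$ elements are a basis of $P\cdot V_D\subset V_{2D}$. Every entry of the first $r'$ columns has order at least $T-T_1$ at $p$. Therefore
\[
r'(T-T_1)\le\ord_p\Delta\le crT_1 .
\]
Since $r\le cr'$, we conclude that $T\le cT_1$.
\end{proof}

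\subsection{The Hilbert-Blumenthal case}\label{ss-hilbert}

\begin{proof}[Proof of Theorem \ref{intro-hilbert}]
Take $m=1$ in Proposition \ref{prop-dim}, at an arbitrary point. A germ $W$ of dimension $k\ge1$ in a leaf of $M$ satisfies $\dim\Zar(W)\ge k+2\sigma\ge3k$. In a leaf of $\Aff^g\times M\subset\widetilde M$, it satisfies $\dim\Zar(W)\ge k+3\sigma\ge4k$. Both foliations have rank $g$, and the dimensions are $3g$ and $4g$. So (\ref{eq-H}) holds at every point in both cases, and Theorem \ref{thm-general} gives the two bounds.
\end{proof}

\begin{obs}\label{rem-obstacle}
The image of a natural map $B_F\to B_g$ has dimension $3g$ and meets leaves in dimension $g$. For $g\ge2$ we have $3<4-2/(g+1)$, so (\ref{eq-H}) fails on $B_g$ along this image. Conjecture \ref{conj} therefore does not follow directly from Theorem \ref{thm-general}. The argument of Paragraph \ref{ss-graph} does not apply either. It uses a group of automorphisms which preserves the foliation and is transitive on the fibers over $U$, and on $M$ the action of $G_0$ does not preserve the foliation.
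\end{obs}

\end{document}
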